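# Recognizing irreducible symplectic manifolds from their Chern numbers

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

An irreducible symplectic manifold is a simply connected compact Kähler manifold whose holomorphic two-forms are the multiples of a symplectic form. In dimension $2n\ge4$ the known deformation classes are those of the Hilbert schemes $K3^{[n]}$, of the generalized Kummer varieties $Kum_n$ [B], and of O'Grady's varieties $OG10$ and $OG6$ [O1, O2]. O'Grady showed that his sixfold is new by proving that its second Betti number is $8$.

The second Betti number also governs the recent classification results, which rest on the proof of the SYZ conjecture by Engel–Mauri [EMau] and by OpenAI. Combining [Gu, FWWZ, FWZ1, FWZ2, FWZ3] one has:

$$\text{if } n=2,\ n=3 \text{ or } n\ge10, \text{ then } b_2\le23, \text{ with equality only for deformations of } K3^{[n]}. \tag{1.1}$$

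Engel and Marquand [EMar] describe a machine-generated argument, which they do not claim to present as a complete proof, that every irreducible symplectic manifold with $b_2\ge5$ is of known type. These methods need a Lagrangian fibration, hence an isotropic class in $H^2$. They do not apply if the Beauville–Bogomolov form is anisotropic, in particular if $b_2=3$. They do not even exclude a rigid manifold with the same Chern numbers as a known example.

In this paper we recognize the known examples from their complex cobordism classes, with no hypothesis on $H^2$. The main result is the following.

**(1.2) Theorem.** *Let $X$ be an irreducible symplectic manifold of dimension $2n\ge4$.*

1. *If $X$ has the Chern numbers of $K3^{[n]}$, then $b_2(X)\ge23$. Hence $X$ is a deformation of $K3^{[n]}$ if $n\le3$ or $n\ge10$.*
2. *If $n\ge18$, then $X$ is a deformation of $K3^{[n]}$ if and only if $\chi(\Omega^1_X)=2-22n$.*
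3. *If $X$ has the Chern numbers of $OG6$, then $b_2(X)=8$, $b_3(X)=0$ and $h^{3,1}(X)=12$. If it has those of $OG10$, then $b_2(X)\ge23$.*
4. *If $n\ge18$ and $\chi(\Omega^1_X)=-2n-2$, the value for $Kum_n$, then $b_2(X)\ge6$.*

We use (1.1) only to pass from $b_2\ge23$ to the deformation type, and we do not use [EMar]. If one grants the classification described there, then in every case of the theorem $X$ is a deformation of the corresponding example, since $\chi(\Omega^1)$ distinguishes the known types. Items (2) and (4) come from an exact formula.

**(1.3) Theorem.** *Let $X$ be an irreducible symplectic manifold of dimension $2n\ge36$, and let $\epsilon:=h^{3,1}-h^{1,1}$. Then $0\le\epsilon\le4$ and*
$$\chi(\Omega^1_X)=-n(b_2-2)+(n-1)\frac{b_3}{2}-(n-2)\epsilon .$$

One would like to prove that $b_2=3$ and $b_2=4$ never occur. We do not prove this. In dimension at least $36$, Theorem (1.3) reduces it to a statement about one Chern number: it would suffice to show that $\chi(\Omega^1_X)$ takes one of its two known values.

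For fourfolds, Item (1) follows at once from Riemann–Roch and (1.1). From dimension six on, the numbers $h^{3,1},h^{5,1},\dots$ enter $\chi(\Omega^1_X)$ with the same sign as $b_2$, and the problem is to bound them. The closest earlier work is that of Guan [Gu] and Beckmann–Song [BS], who apply the Hodge–Riemann relations to $c_2$ and bound $b_2$ from above. We apply these relations to the Atiyah class, in the setting of Rozansky–Witten theory [RW, K, HS]. The numerical characterizations of $K3^{[2]}$ in [O3, DHMV] are of a different kind, as their hypotheses concern $H^2$.

The paper is organized as follows. In §2 we bound the partial traces of the square of a class of degree one. In §3 we decompose the square of the Atiyah class. The norms of its components depend on a single number $s$, which is determined by the Chern numbers. In §4 we combine these results with the fact that the Atiyah class annihilates cohomology. We obtain an inequality which is an equality for both of O'Grady's varieties. In §5 we prove the two theorems.

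### Notation

Throughout, $X$ is irreducible symplectic of dimension $D:=2n\ge4$, with symplectic form $\sigma$ and a fixed Ricci-flat Kähler metric. A unitary representation $U$ of the holonomy group $Sp(n)$ defines a Hermitian holomorphic bundle, again denoted by $U$. Formulae with indices refer to local $Sp(n)$-frames. The standard representation $E$ gives $T_X\cong\Omega^1_X$.

For $0\le q\le n$ let $V_q\subset\bigwedge^qE$ be the primitive part, and set
$$d_q:=\dim V_q=\binom{D+2}{q}\frac{n+1-q}{n+1},\qquad x_q:=q(D+2-q),$$
$$p_q:=h^1(V_q)=h^{q,1}-h^{q-2,1}.$$
Thus $p_1=b_2-2$, $p_2=b_3/2$ and $p_3=\epsilon$. Since $h^{1,q}=h^{q,1}=h^{1,2n-q}$, we have
$$-\chi(\Omega^1_X)=\sum_{q=1}^n(-1)^{q-1}(n+1-q)\,p_q. \tag{1.4}$$
The value of $-\chi(\Omega^1)$ is $22n-2$ for $K3^{[n]}$ and $2n+2$ for $Kum_n$ [GS]. It is $24$ for $OG6$ [MRS] and $111$ for $OG10$ [dCRS].

## 2. An application of the Hodge–Riemann relations.

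### 2.1. Hodge theory of tensor bundles

We recall some facts due to Verbitsky [V]. The quaternionic structure gives a parallel antilinear automorphism $a\mapsto a^*$ of the algebra $\bigwedge^{0,\bullet}$. In a suitable unitary frame $e_1,f_1,\dots,e_n,f_n$ of $\bigwedge^{0,1}$ we have $e_i^*=f_i$ and $f_i^*=-e_i$, and $\eta:=\sum e_i\wedge f_i$ is a constant multiple of $\bar\sigma$. Applied to components, $*$ takes $U$-valued forms to $\overline U$-valued forms.

By the Lichnerowicz formula, twice the Dolbeault Laplacian on $\bigwedge^{0,\bullet}\otimes U$ equals $\nabla^*\nabla+\sum\xi_a\otimes F_a$, where the $\xi_a$ and $F_a$ act through the real Lie algebra $\mathfrak{sp}(n)$. Hence the Laplacian commutes with $*$, with multiplication by $\eta$, and with the adjoint of that multiplication.

Normalize $\int\colon H^{2n}(\mathcal O_X)\to\mathbb C$ by $\int\eta^n=1$. For a $(0,1)$-form $a$ and a primitive $(0,2)$-form $b$ we have, pointwise,
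$$a\,a^*\eta^{n-1}=\frac{|a|^2}{n}\,\eta^n,\qquad b\,b^*\eta^{n-2}=-\frac{|b|^2}{n(n-1)}\,\eta^n. \tag{2.1.1}$$
Since $H^2(\mathcal O_X)=\mathbb C\eta$, the equation $\sum_i\alpha_i\beta_i^*=(\alpha,\beta)\,\eta$ defines a positive definite Hermitian form on $H^1(U)$. If $U$ is irreducible and non-trivial, then $H^0(U)=0$ by Bochner's principle, so every class in $H^2(U)$ is primitive.

We call $\Gamma\in H^2(\operatorname{End}U)$ *Hermitian* if $\Gamma_{ik}^*=\Gamma_{ki}$. On Hermitian classes we have the real symmetric form
$$\langle\Gamma,\Gamma'\rangle:=\int\operatorname{tr}(\Gamma\Gamma')\,\eta^{n-2}.$$
By (2.1.1) it is negative definite on primitive classes. We set $N(\Gamma):=-\langle\Gamma_0,\Gamma_0\rangle\ge0$, where $\Gamma_0$ is the primitive part of $\Gamma$. If $U$ is irreducible and $\operatorname{tr}\Gamma=\eta$, then $\Gamma=\eta\,\mathrm{Id}/\dim U+\Gamma_0$, and
$$\langle\Gamma,\Gamma\rangle=\frac1{\dim U}-N(\Gamma). \tag{2.1.2}$$

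### 2.2. Partial traces

The two partial traces of a rank-one projector on a tensor product have the same norm, a familiar fact in quantum information theory. The following is its analogue for anticommuting entries.

**(2.2.1) Lemma.** *Let $U,W$ be irreducible, and let $\alpha^1,\dots,\alpha^m\in H^1(U\otimes W)$ be orthonormal. Let $\Gamma_U\in H^2(\operatorname{End}U)$ and $\Gamma_W\in H^2(\operatorname{End}W)$ be the partial traces of $\frac1m\sum_a\alpha^a(\alpha^a)^*$. Then*
$$N(\Gamma_U)+\frac1mN(\Gamma_W)\le\frac1{\dim U}+\frac1{m\dim W},$$
*with equality if $m=1$.*

*Proof.* Regard $m^{-1/2}(\alpha^1,\dots,\alpha^m)$ as a matrix $(A_{ik})$ of one-forms, with rows indexed by a basis of $U$ and columns by a basis of $W\otimes\mathbb C^m$. Then $(\Gamma_U)_{ij}=\sum_kA_{ik}A_{jk}^*$. Set $\widetilde\Gamma_{kl}:=\sum_iA_{ik}A_{il}^*$. Both classes are Hermitian of trace $\eta$. Since one-forms anticommute,
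$$\operatorname{tr}\Gamma_U^2=\sum A_{ik}A_{jk}^*A_{jl}A_{il}^*=-\sum A_{ik}A_{il}^*A_{jl}A_{jk}^*=-\operatorname{tr}\widetilde\Gamma^2 .$$
The $(a,b)$ block of $\widetilde\Gamma$ has trace $\delta_{ab}\eta/m$, so the non-primitive part of $\widetilde\Gamma$ is $\eta\,\mathrm{Id}/(m\dim W)$. Therefore
$$N(\Gamma_U)+N(\widetilde\Gamma)=\frac1{\dim U}+\frac1{m\dim W}.$$
The orthogonal projection of $\widetilde\Gamma$ to $\operatorname{End}W\otimes\mathrm{Id}$ is $\Gamma_W\otimes\mathrm{Id}/m$. Hence $N(\widetilde\Gamma)\ge N(\Gamma_W)/m$, with equality if $m=1$. ∎

## 3. Analysis of the Atiyah class.

### 3.1. Quadratic elements acting on $V_j$

Let $\mathfrak g:=\mathfrak{sp}(E)\cong S^2E$, and let $\{t_A\}$ be a basis of Hermitian elements with $\operatorname{tr}_E(t_At_B)=\delta_{AB}$. The Casimir element $\sum t_A^2$ acts on $V_j$ as $x_j/2$. We have an orthogonal decomposition into irreducible representations
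$$S^2\mathfrak g=S^4E\oplus M_2\oplus M_1\oplus\mathbb C,$$
where $M_1\cong V_2$ and $M_2$ has highest weight $(2,2)$.

For $g=\sum g^{AB}t_A\otimes t_B\in S^2\mathfrak g$ let $K_j(g):=\sum g^{AB}t_At_B\in\operatorname{End}V_j$. The map $K_j$ kills $S^4E$, because the weights of $\operatorname{End}V_j$ have coordinates at most $2$. By Schur's lemma the images of $M_1$ and $M_2$ are traceless and mutually orthogonal, and there are constants $\lambda_\mu(j)$ such that
$$|K_j(g)|^2=d_j\lambda_\mu(j)|g|^2\qquad\text{for } g\in M_\mu .$$

**(3.1.1) Lemma.** *Keep notation as above, and view $V_j$ inside $E^{\otimes j}$.*

1. *If $g\in M_1$, then $K_j(g)$ is the compression to $V_j$ of $\frac{D+4-2j}{D+2}\sum_iK_1(g)_i$. If $g\in M_2$, it is the compression of $\sum_{i\ne k}g_{ik}$. Here subscripts indicate the tensor factors acted on.*
2. *We have*
$$\lambda_1(j)=\frac{x_j(D-2j)(D+4-2j)}{4D(D+1)(D-2)},\qquad \lambda_2(j)=\frac{3x_j(j-1)(D+1-j)}{(D+1)D(D-1)(D-2)}.$$

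*Proof.* Item (1). On $E^{\otimes j}$ the element $\sum g^{AB}t_At_B$ acts as $\sum_iK_1(g)_i+\sum_{i\ne k}g_{ik}$. This gives the second assertion, because $K_1(M_2)=0$.

The elements of $M_1$ are the tensors $g_b^{AB}=\operatorname{tr}(b\,t_At_B)$, where $b\in\operatorname{End}E$ is traceless and self-adjoint for $\sigma$. Equivalently,
$$g_b=\tfrac12\sum_At_A\otimes(bt_A+t_Ab).$$
For $Y\in\operatorname{End}E$ with $\sigma$-adjoint $Y^\sigma$ we have $\sum t_AYt_A=\frac12(\operatorname{tr}Y+Y^\sigma)$. Hence $K_1(g_b)=\frac{D+2}4b$. Since $\sum t_A\otimes t_A$ acts on $V_2$ as $-\frac12$, the compression of $(g_b)_{ik}$ to $V_j$ equals that of $-\frac12b_k$. So $K_j(g_b)$ is the compression of $\left(\frac{D+2}4-\frac{j-1}2\right)\sum_ib_i$, as claimed. The map $b\mapsto g_b$ is adjoint to $K_1$, so we also get
$$|K_1(g)|^2=\tfrac{D+2}4|g|^2\qquad\text{for } g\in M_1. \tag{3.1.2}$$

Item (2). Let $H_1,\dots,H_n$ be the standard Cartan elements, with $|H_i|^2=2$. The character of $V_j$ is the coefficient of $z^j$ in $(1-z^2)\prod_i\left(1+z(y_i+y_i^{-1})+z^2\right)$. Hence on $V_j$
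$$\frac{\operatorname{tr}H_1^2}{d_j}=\frac{\operatorname{tr}H_1^4}{d_j}=\frac{2x_j}{D(D+1)}=:\tau,\qquad \frac{\operatorname{tr}H_1^2H_2^2}{d_j}=\frac{4x_j(j-1)(D+1-j)}{(D+1)D(D-1)(D-2)}.$$

First let $g=\frac12(H_1\otimes H_2+H_2\otimes H_1)$. Then $|g|^2=2$ and $K_1(g)=0$, so $g\in S^4E\oplus M_2$. In $E^{\otimes4}$ it is a multiple of the sum of $8$ of the $24$ orderings of four basis vectors. Thus its $S^4E$-component carries one third of $|g|^2$, and its $M_2$-component has squared norm $4/3$. Since $K_j(g)=H_1H_2$, we get $\lambda_2(j)$.

Next let $g=H_1\otimes H_1$, so that $|g|^2=4$. It involves $4$ of the $6$ orderings of its factors. Using this and (3.1.2), its components in $S^4E$, $\mathbb C$ and $M_1$ have squared norms
$$\frac83,\qquad\frac8{D(D+1)},\qquad\frac{8(D-2)}{D(D+2)}.$$
The remainder lies in $M_2$. Taking the norm of the traceless part of $K_j(g)=H_1^2$ gives
$$\tau-\tau^2=\frac{8(D-2)}{D(D+2)}\lambda_1(j)+\frac{4(D-1)(D-2)}{3(D+1)(D+2)}\lambda_2(j),$$
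and this determines $\lambda_1(j)$. ∎

### 3.2. The square of the Atiyah class

Let $R=\sum R^At_A\in H^1(\Omega^1_X\otimes\mathfrak g)$ be the Atiyah class. Its harmonic representative is the curvature, so $R\ne0$. We rescale it to have norm one. The curvature is a real section of $S^4E$. Hence, identifying indices by means of $\sigma$, the class $R$ lies in $H^1(S^3E)$, and $R^*$ is a constant multiple of $R$ [RW, K].

The curvature of $U$ acts on forms as $\bar\partial\nabla^{1,0}+\nabla^{1,0}\bar\partial$. Therefore
$$\sum_AR^A\,t_A\alpha=0\quad\text{in } H^2(\Omega^1_X\otimes U),\qquad\text{for all }\alpha\in H^1(U). \tag{3.2.1}$$

Let $G\in H^2(\operatorname{End}\mathfrak g)$ be the partial trace of $RR^*$, that is $G^{AB}=\sum_vR_v^A(R_v^B)^*$. Up to a constant, $G_{ab,cd}=\sigma^{ef}R_{abe}R_{cdf}$. Equation (3.2.1) for $\alpha=R$ is the Jacobi identity
$$G_{ab,cd}+G_{ac,db}+G_{ad,bc}=0.$$
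It says that $G$ takes values in the kernel of $S^2E\otimes S^2E\to E\otimes S^3E$, which is $M_2\oplus M_1\oplus\mathbb C$. Thus
$$G=\frac{\eta\,\mathrm{Id}}{\dim\mathfrak g}+G_1+G_2,\qquad G_\mu\in H^2(M_\mu).$$

Let $B:=K_1(G)$. By the symmetry of $R$, it is identified with the other partial trace of $RR^*$. By (3.1.2) we have $N(B)=\frac{D+2}4N(G_1)$. Lemma (2.2.1) with $m=1$ now gives
$$\frac{D+6}4N(G_1)+N(G_2)=\frac1D+\frac2{D(D+1)}.$$
Hence there is a number $s\in[0,1]$ such that
$$N(G_1)=\frac{4(1-s)(D+3)}{D(D+1)(D+6)},\qquad N(G_2)=\frac{s(D+3)}{D(D+1)}. \tag{3.2.2}$$
Set $u:=\langle B,B\rangle=1/D-N(B)$. Then
$$1-s=(1-Du)\frac{(D+1)(D+6)}{(D+2)(D+3)}. \tag{3.2.3}$$

### 3.3. The value of $s$

**(3.3.1) Proposition.** *The numbers $u$ and $s$ depend only on the Chern numbers of $X$. For $K3^{[n]}$,*
$$s=\frac{2D(D^2-16)}{3(D+2)(D+3)(D+6)}. \tag{3.3.2}$$
*The same formula, with $D=10$, holds for $OG10$. For $OG6$ we have $u=1/12$ and $s=5/12$.*

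*Proof.* The computation is essentially that of [BS]. By [HS, N] the Chern number $A:=\int_X\sqrt{td_X}$ is positive, and there is a multiple $\ell$ of the Beauville–Bogomolov form such that
$$\int_X\sqrt{td_X}\,e^\omega=A(1+\ell(\omega))^n\qquad\text{for all }\omega\in H^2(X;\mathbb C). \tag{3.3.3}$$
Moreover, by [N], $\int_Xtd_X\,e^\omega$ is a polynomial $P(\ell(\omega))$ whose coefficients are universal combinations of Chern numbers.

Under $\sigma$, the class $c_2\in H^2(\Omega^2_X)$ corresponds to a non-zero multiple of $B$. The Pfaffian expansion
$$\operatorname{Pf}(1+tB)=1+\tfrac t2\operatorname{tr}B+\tfrac{t^2}8\left((\operatorname{tr}B)^2-2\operatorname{tr}B^2\right)+\cdots$$
therefore gives
$$\int_Xc_2^2(\sigma\bar\sigma)^{n-2}\cdot\int_X(\sigma\bar\sigma)^n=\frac n{n-1}(1-2u)\left(\int_Xc_2(\sigma\bar\sigma)^{n-1}\right)^2.$$
Take $\omega=\sigma+\bar\sigma$, and recall that $\sqrt{td_X}=1+c_2/24+\cdots$. By (3.3.3) the last equation becomes
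$$\int_X(c_2/24)^2e^\omega=n(n-1)(1-2u)A\,\ell^{n-2}.$$
Squaring $\sqrt{td_X}$ and using (3.3.3) again, we get
$$P(\ell)=A\left(\ell^n+2n\,\ell^{n-1}+2n(n-1)(1-u)\,\ell^{n-2}+\cdots\right).$$
This proves the first assertion. It also shows that if the roots of $P$ have mean $\rho$ and variance $v$, then $u=v/((n-1)\rho^2)$.

The roots are proportional to $2,3,\dots,n+1$ for $K3^{[n]}$ [EGL] and for $OG10$ [R]. They are proportional to $1,2,3$ for $OG6$ [R]. Thus $u=\frac{n+1}{3(n+3)^2}$ in the first two cases, and $u=\frac1{12}$ in the third. Now apply (3.2.3). ∎

## 4. The main inequality.

Let $\gamma:=\frac{3(D+3)}{(D-1)(D-2)}$. For $2\le q\le n$ and $0\le j\le q$ set
$$\psi_1(q,j):=\frac{(D+6)(D-2)}{D+3}\cdot\frac{(D+2-q)^2}{(D+4-2q)^2}\cdot\frac{j(D+4-2j)}{(D+2-j)(D-2j)}\qquad(j<n),$$
$$\psi_2(q,j):=\frac1\gamma\cdot\frac{(D+2-q)^2}{(q-1)^2}\cdot\frac{j(j-1)}{(D+2-j)(D+1-j)}.$$
Both are non-decreasing in the integer $j$.

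**(4.1) Proposition.** *Let $q=j+k\le n$, with $j\ge2$ and $k\ge0$, and suppose that $p_q\ge m\ge1$. Set*
$$w:=\frac{md_k}{md_k+d_j},\qquad\Psi_\mu:=w\,\psi_\mu(q,j)+(1-w)\,\psi_\mu(q,k).$$
*Then*
$$F:=\frac{1-s}{\Psi_1}+\frac s{\Psi_2}\ \ge\ 1,$$
*where the first summand is omitted if $q=n$. Furthermore $p_1\le1/u-D$ whenever $u>0$.*

*Proof.* Choose orthonormal classes $\alpha^1,\dots,\alpha^m\in H^1(V_q)$. For $0\le i\le q$ we have $V_q\subset V_i\otimes V_{q-i}\subset E^{\otimes q}$. Let $\Gamma_i\in H^2(\operatorname{End}V_i)$ be the corresponding partial trace of $\frac1m\sum\alpha^a(\alpha^a)^*$. By antisymmetry it does not depend on which $i$ factors are kept.

Multiplying (3.2.1) by $\sum_B(R^B)^*t_B$ and contracting the $\Omega^1_X$-indices, we get $K_q(G)\alpha^a=0$. Hence $\langle K_q(G),\Gamma_q\rangle=0$. The scalar part of $K_q(G)$ is $c\,\eta$, where $c:=x_q/(D(D+1))$. Thus
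$$\zeta_1+\zeta_2=1,\qquad\text{where }\zeta_\mu:=-\tfrac1c\langle K_q(G_\mu),\Gamma_q\rangle. \tag{4.2}$$

Let $a_1(i):=i(D+4-2i)$ and $a_2(i):=i(i-1)$. By Item (1) of (3.1.1),
$$\langle K_i(G_\mu),\Gamma_i\rangle=-\frac{a_\mu(i)}{a_\mu(q)}\,c\,\zeta_\mu .$$
The classes $K_i(G_1)$ and $K_i(G_2)$ are primitive and orthogonal, and $N(K_i(G_\mu))=d_i\lambda_\mu(i)N(G_\mu)$. Bessel's inequality gives
$$d_iN(\Gamma_i)\ge\sum_{\mu=1}^2\frac{a_\mu(i)^2c^2\zeta_\mu^2}{a_\mu(q)^2\lambda_\mu(i)N(G_\mu)}=\psi_1(q,i)\frac{\zeta_1^2}{1-s}+\psi_2(q,i)\frac{\zeta_2^2}s .$$
The equality follows from Item (2) of (3.1.1) and from (3.2.2). Terms with $a_\mu(i)=0$ are read as zero. If $K_q(G_\mu)=0$, then $\zeta_\mu=0$ and we drop the $\mu$-th term throughout. This happens if $G_\mu=0$. It also happens if $\mu=1$ and $q=n$, because $\lambda_1(n)=0$.

Lemma (2.2.1), applied to $V_j\otimes V_k$, reads
$$w\,d_jN(\Gamma_j)+(1-w)\,d_kN(\Gamma_k)\le1.$$
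Hence $\Psi_1\zeta_1^2/(1-s)+\Psi_2\zeta_2^2/s\le1$. By (4.2) and the Cauchy–Schwarz inequality, $1=(\zeta_1+\zeta_2)^2\le F$.

Finally take $q=1$ and $m=p_1$. As above $\langle B,\Gamma_1\rangle=0$, so $D^{-2}\le N(B)N(\Gamma_1)$. Lemma (2.2.1) with $W=\mathbb C$ gives $N(\Gamma_1)\le1/D+1/m$. Therefore $1\le(1-Du)(1+D/m)$, that is $u(m+D)\le1$. ∎

The last assertion of (4.1) is the bound of Beckmann and Song [BS].

**(4.3) Remark.** The inequality $F\ge1$ is sharp. For $n=q=j=3$ we have $\psi_2(3,3)=25/18$ and $d_3=14$, so it reads
$$\frac{p_3}{p_3+14}\le\frac{18}{25}\,s. \tag{4.4}$$
Equality holds for $OG6$, where $s=5/12$ and $p_3=6$. It also holds for $K3^{[3]}$, where $s=5/54$ and $p_3=1$. For $OG10$ we have $s=35/156$ and $p_5=1$. Taking $q=5$, $j=3$, $m=1$ gives
$$\frac1F=\frac27\cdot\frac{21}{10}+\frac57\cdot\frac{14}{25}=1.$$

## 5. Proof of Theorems (1.2) and (1.3).

In this section we apply (4.1) with $j=\lceil q/2\rceil$ and $k=\lfloor q/2\rfloor$. If $F<1$ for a given $m$, then $p_q<m$.

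### 5.1. Estimates for $F$

Assume $D\ge20$. For $q\ge4$ we have $\Psi_\mu\ge\psi_\mu(q,k)$. Since $D+4-2q\le D+2-q$ and $(D+3)D\le(D+6)(D-2)$, we get
$$\frac1{\Psi_1}\le\frac1k\cdot\frac{D-2k}{D+4-2k}<\frac12. \tag{5.1.1}$$
Since $q\le2k+1$, we also get
$$\frac1{\Psi_2}\le\gamma\,h(k),\qquad h(k):=\frac{4k(D+2-k)(D+1-k)}{(k-1)(D+1-2k)^2}. \tag{5.1.2}$$
The second derivative of $\log h$ is positive on the real interval $[2,D/4]$, so $h$ is convex there. Moreover
$$h(2)=\frac{8D(D-1)}{(D-3)^2},\qquad h(3)=\frac{6(D-1)(D-2)}{(D-5)^2},\qquad h(D/4)\le\frac{9D}{D-4}. \tag{5.1.3}$$
These three expressions decrease with $D$.

For $q=3$ and $m=5$ we have
$$\frac1{\Psi_1}\le\frac1{\psi_1(3,1)}=\frac{(D+3)(D-2)^2(D+1)}{(D+6)(D-1)^2(D+2)}<1,\qquad\frac1{\Psi_2}=\gamma\,\frac{D^2+9D-2}{5(D-1)}. \tag{5.1.4}$$

### 5.2. Proof of Theorem (1.3)

Let $D\ge36$ and $q\ge4$. Then $\gamma\le117/1190$, and $h(k)\le81/8$ by (5.1.3) and convexity. The product of these two bounds is less than $1$. By (5.1.1) and (5.1.2) we get $F<1$ for every $s\in[0,1]$. Hence $p_q=0$.

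The second quantity in (5.1.4) is less than $1$ exactly when $2D^3-56D^2-50D+8>0$. This holds for $D\ge30$, so
$$p_3\le4\qquad\text{if }n\ge15. \tag{5.2.1}$$
The theorem now follows from (1.4). ∎

### 5.3. Dimensions below $36$

**(5.3.1) Proposition.** *Assume that $s$ is given by (3.3.2).*

1. *If $n\ge6$, then $p_q=0$ for $4\le q\le n$. Furthermore $p_3\le4$, and $p_3\le3$ if $n\le9$.*
2. *If $n=4$ or $n=5$, then $p_3\le2$. If $n=5$, then $p_5\le1$.*

*Proof.* The case $n\ge18$ was treated in Subsection 5.2. Suppose that $10\le n\le17$. The right-hand side of (3.3.2) increases with $D$, so $1-s\le0.611$. Also
$$s\gamma=\frac{2D(D^2-16)}{(D-1)(D^2-4)(D+6)}\le\frac{2D}{(D-1)(D+6)}. \tag{5.3.2}$$
Thus $s\gamma\le0.0786$ for $D=20$, and $s\gamma\le0.0749$ for $D\ge22$. We check that $F<1$ in four cases.

*Case $q\ge6$.* Since $D\le34$, Inequalities (5.1.1) and (5.1.2) give $F\le0.535/k+0.0786\,h(k)$. This function is convex on $[3,D/4]$. By (5.1.3) it is at most $0.90$ at $k=3$, and at most $0.992$ at $k=D/4$.

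*Case $q=5$.* The quantity
$$\frac1{\psi_1(5,2)}=\frac{(D+3)(D-4)(D-6)^2}{2(D+6)(D-2)(D-3)^2}$$
increases with $D$. It is at most $0.267$ for $D=20$, and at most $0.354$ for $D\le34$. Hence $F\le0.164+0.827$ for $D=20$, and $F\le0.217+0.767$ for $D\ge22$.

*Case $q=4$.* Here $s/\Psi_2=\frac92s\gamma\,D(D-1)/(D-2)^2\le0.42$, and the first summand of $F$ is at most $0.31$.

*Case $q=3$, $m=5$.* By (5.2.1) we may assume $D\le28$. The bound for $1/\Psi_1$ in (5.1.4) increases with $D$, so it is at most $0.818$. The bound for $s/\Psi_2$ given by (5.1.4) and (5.3.2) decreases with $D$, so it is at most $0.493$. Hence $F\le0.993$.

For $4\le n\le9$ we evaluate the rational number $F$ directly. In the following table $m=4$ for $q=3$, and $m=1$ for $q\ge4$. The values are rounded up.

| | $q=3$ | $4$ | $5$ | $6$ | $7$ | $8$ | $9$ |
|---|---|---|---|---|---|---|---|
| $n=6$ | 0.87 | 0.82 | 0.99 | 0.80 | | | |
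| $n=7$ | 0.89 | 0.75 | 0.92 | 0.71 | 0.85 | | |
| $n=8$ | 0.90 | 0.69 | 0.86 | 0.63 | 0.77 | 0.69 | |
| $n=9$ | 0.90 | 0.65 | 0.82 | 0.57 | 0.70 | 0.61 | 0.73 |

For $(n,q,m)=(4,3,3)$, $(5,3,3)$ and $(5,5,2)$ the values, rounded up, are $0.88$, $0.96$ and $0.81$. ∎

### 5.4. Proof of Theorem (1.2)

*Items (1) and (2).* Assume that $X$ has the Chern numbers of $K3^{[n]}$, or that $n\ge18$ and $\chi(\Omega^1_X)=2-22n$. Then the right-hand side of (1.4) equals $22n-2$. Suppose that $p_1\le20$.

For $n\le5$ we bound that right-hand side directly, using (3.3.1), (4.4) and (5.3.1). For $n=2,3,4,5$ it is at most $40$, $61$, $84$, $107$ respectively. The required values are $42$, $64$, $86$, $108$, a contradiction.

Now let $n\ge6$. By (5.3.1), or by Theorem (1.3), Equation (1.4) becomes
$$(n-1)t=20-p_1+p_3,\qquad t:=p_1-p_2+p_3-22 .$$
The right-hand side is non-negative. It vanishes only if $p_1=20$ and $p_3=0$, and then $t\le-2$, which is absurd. Thus $t\ge1$. It follows that $p_1\ge23-p_3$, and hence
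$$n-1\le20-p_1+p_3\le2p_3-3.$$
This is impossible, because $p_3\le3$ for $6\le n\le9$ and $p_3\le4$ for $n\ge10$.

Therefore $b_2(X)=p_1+2\ge23$. The assertions on the deformation type follow from (1.1). The converse in Item (2) holds because Chern numbers are deformation invariants.

*Item (3).* If $X$ has the Chern numbers of $OG6$, then $u=1/12$ and $s=5/12$ by (3.3.1). Thus $p_1\le6$ by (4.1), and $p_3\le6$ by (4.4). Equation (1.4) reads $3p_1-2p_2+p_3=24$, which forces $(p_1,p_2,p_3)=(6,0,6)$. Hence $b_2=8$, $b_3=0$ and $h^{3,1}=12$.

If $X$ has the Chern numbers of $OG10$, then (5.3.1) applies, and
$$111\le5p_1+3p_3+p_5\le5p_1+7.$$
Hence $p_1\ge21$.

*Item (4).* By Theorem (1.3), $n-1$ divides $4-p_1+p_3$. If $p_1\le3$, this integer lies between $1$ and $7$, whereas $n-1\ge17$. Hence $p_1\ge4$. ∎
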